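# The Kneser problem is PPAD-hard and lies in PPADS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kneser–Lovász theorem says that every coloring of the $k$-subsets of $[n]$ with $n-2k+1$ colors gives two disjoint sets the same color. Deng, Feng and Kulkarni asked whether finding such a pair is PPA-complete, as it is for the Borsuk–Ulam theorem. We show that the answer is no unless PPA ⊆ PPADS, and that it is unconditionally no for black-box reductions. The reason is a new proof of the theorem, which reduces the search to a pigeonhole principle. We also prove the first hardness result for the problem: it is PPAD-hard, even with only $n^\varepsilon$ colors and $n-2k\ge n^{1/2-\varepsilon}$, and it requires $2^{n^{\Omega(1)}}$ randomized queries.

## 1. Introduction

An instance of KNESER consists of integers $n\ge 2k\ge2$ and a circuit with $n$ inputs that computes a coloring
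$$c:\binom{[n]}k\to[m],\qquad m=n-2k+1.$$
The task is to find a *monochromatic edge*, that is, two disjoint sets of the same color. One exists by Lovász's theorem [14].

Lovász's proof uses the Borsuk–Ulam theorem. Matoušek's combinatorial proof [15] uses the parity argument behind Tucker's lemma. Istrate and Crăciun [12] asked how much logical strength the theorem really needs. They noted that proofs as simple as those of the pigeonhole principle would seem to require radically different ideas.

The classes of total search problems [17, 4] make this question precise. Suppose circuits describe an exponentially large digraph with in-degrees and out-degrees at most 1, and a source is given.

- PPADS consists of the problems reducible to finding a sink. It is contained in the pigeonhole class PPP.
- PPAD is the subclass in which a second source is also accepted as an answer.
- PPA is the undirected analogue. It captures the parity argument and the Borsuk–Ulam theorem.

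We have PPAD ⊆ PPA ∩ PPADS. Relative to an oracle, PPA is not contained even in PPP [4].

### Previous results

For fixed $k$, counting replaces topology in all but finitely many cases and gives short propositional proofs. See Aisenberg, Bonet, Buss, Crăciun and Istrate [2], and Istrate, Bonchiş and Crăciun [13]. Haviv [10] gave a randomized algorithm with running time $n^{O(1)}k^{O(k)}$. These methods do not help when $k$ is comparable to $n$.

In general, KNESER was known to lie in PPA. Deng, Feng and Kulkarni [6] proved that the octahedral Tucker problem is PPA-complete and asked whether KNESER is too. Haviv [9] proved PPA-completeness for Schrijver's strengthening, in which both sets must be independent in the $n$-cycle. He also asked for query lower bounds. His later paper [11] records that the question of [6] is open and that no hardness result is known for KNESER. I know of no subsequent progress on it.

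### New results

**Theorem 1.** KNESER lies in PPADS. The reduction uses the coloring only as an oracle.

Consequently, KNESER is not PPA-complete unless PPA ⊆ PPADS. By [4], it is not PPA-hard under black-box reductions.

**Theorem 2.** Fix $0<\varepsilon<1/4$. KNESER is PPAD-hard, even on instances that have $n-2k\ge n^{1/2-\varepsilon}$ and use at most $n^\varepsilon$ colors. If the coloring is given as an oracle, such instances require $2^{n^{\Omega(1)}}$ queries from any bounded-error randomized algorithm, for infinitely many $n$.

The proof of Theorem 1 also gives the following bound. The parity proof gives a bound of this kind only in characteristic 2.

**Corollary 3.** Over $\mathbb Q$, the equations
$$\sum_{j=1}^m X_{S,j}=1\quad\text{for all }S,\qquad X_{S,j}X_{T,j}=0\quad\text{for all }j\text{ and disjoint }S,T$$
have a Nullstellensatz refutation of degree at most $2mn+1$.

For $k=\Omega(n)$, this degree is polylogarithmic in the number of variables. I do not determine whether KNESER lies in PPAD itself.

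Sections 2 and 3 are independent and use separate notation. In both, $\operatorname{clip}(s)=\min(1,\max(0,s))$, and $\|s\|$ is the distance from the real number $s$ to the nearest integer.

## 2. Membership in PPADS

Put $D=mn$ and $e(t)=\exp(2\pi\sqrt{-1}\,t)$. Write points of $\mathbb R^{2D}$ as $z=(x,y)$ with $x,y\in\mathbb R^D$. A function $F:\mathbb R^{2D}\to\mathbb C$ has *weight* $w$ if
$$F(x+p,y+q)=e(w\,p\cdot y)\,F(x,y)\qquad\text{for all }p,q\in\mathbb Z^D .$$

From the coloring we build $D$ functions of positive weight whose common zeros reveal monochromatic edges. A common zero exists because a Chern number on the torus is a positive integer. We prove this by an explicit flow, so no knowledge of Chern classes is needed.

### 2.1 Sign patterns with few sign changes

For $i\in[n]$ and $\xi,\eta\in\mathbb R$, let $\beta=\operatorname{clip}\big(n(\xi-\lfloor\xi\rfloor)-i+1\big)$ and define
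$$\varphi_i(\xi,\eta)=e(\lfloor\xi\rfloor\eta)\,\big(1-\beta+\beta e(\eta)\big),\qquad 
\psi_i(\xi,\eta)=e(\lfloor\xi\rfloor\eta)\min(\beta,1-\beta).$$
Both functions are continuous, including at integer $\xi$. Both are 1-periodic in $\eta$, and both are multiplied by $e(\eta)$ when $\xi$ increases by 1. Since $|\varphi_i|\ge 1-2|\psi_i|$, we have $\max(|\varphi_i|,|\psi_i|)\ge1/3$. For each $\xi$, at most one of $\psi_1,\dots,\psi_n$ is nonzero.

Define functions $a_{i,l}$ of weight 1 by
$$\prod_{s=1}^D\big(\varphi_i(x_s,y_s)+\psi_i(x_s,y_s)X\big)=\sum_{l=0}^D a_{i,l}(z)X^l. \tag{1}$$
If $d_i(z)$ is the degree of this polynomial in $X$, then $\sum_i d_i(z)\le D$. For $t\in\mathbb R/\mathbb Z$, set
$$P_i(z,t)=\operatorname{Re}\sum_{l=0}^D\big(a_{i,l}(z)e(t)\big)^{2l+1}.$$
Then
$$P_i(z,t+\tfrac12)=-P_i(z,t),\qquad P_i\big(z+(p,q),\,t-p\cdot y\big)=P_i(z,t). \tag{2}$$
For $z\in[-1,2]^{2D}$, the functions $P_i$ are bounded and Lipschitz with constants $2^{\mathrm{poly}(n)}$. At rational points they can be evaluated to polynomially many bits in polynomial time.

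**Lemma 4.** There is $\mu=2^{-\mathrm{poly}(n)}$ with the following property. Given a rational $z\in[0,1]^{2D}$, one can compute in polynomial time a rational $t(z)$ and a $k$-set $S(z)$ such that
$$P_i(z,t')\ge\mu\qquad\text{whenever } i\in S(z)\text{ and }\|t'-t(z)\|\le \tfrac1{8n}.$$

*Proof.* The Mahler measure of a polynomial $R=a\prod(X-\zeta)$ is $\mathcal M(R)=|a|\prod\max(1,|\zeta|)$. It is multiplicative. If $R$ has degree $g$ and its largest coefficient has modulus $H$, then
$$2^{-g}H\le\mathcal M(R)\le(g+1)H.$$
The polynomial (1) has measure at least $3^{-D}$. Hence for each $i$ some $|a_{i,l}|$ is at least $6^{-D}$.

Write $P_i(z,t)=e(-(2d_i+1)t)\,R_i(e(t))$. The polynomial $R_i$ has degree $4d_i+2$ and a coefficient of modulus at least $\frac12 6^{-D(2D+1)}$. Let $Z_i\subset\mathbb R/\mathbb Z$ be the set of arguments, divided by $2\pi$, of its nonzero roots.

Put $\rho=1/(50D)$, and suppose $t'$ has distance at least $\rho$ from $Z_i$. Every root $\zeta$ of $R_i$ then satisfies $|e(t')-\zeta|\ge\rho$. If $|\zeta|\ge2$, it also satisfies $|e(t')-\zeta|\ge|\zeta|/2$. Thus $|e(t')-\zeta|\ge\frac\rho2\max(1,|\zeta|)$ in all cases, and
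$$|P_i(z,t')|\ \ge\ 3\mu:=\tfrac12(\rho/4)^{4D+2}\,6^{-D(2D+1)}. \tag{3}$$

Call $i$ *unsteady* at $t$ if $t$ is within $\frac1{8n}+2\rho$ of $Z_i$, and *steady* otherwise. For uniformly random $t$, the expected number of unsteady elements is at most
$$(4D+2n)\Big(\frac1{4n}+4\rho\Big)=m+\frac12+(16D+8n)\rho<m+1 .$$
So at some $t$ at least $n-m=2k-1$ elements are steady.

Round this $t$ to a multiple of $\rho$. For those $2k-1$ elements, (3) holds throughout the window $\|t'-t\|\le\frac1{8n}$, so each has constant sign there. At least $k$ of them have the same sign. Replacing $t$ by $t+\frac12$ if necessary, we get $k$ elements with $P_i\ge3\mu$ on the window.

To compute a suitable pair, use Taylor expansion to approximate each $P_i(z,\cdot)$ on $[-1,2]$, within $\mu$, by a rational polynomial. Try all $50D$ multiples of $\rho$. For each, use Sturm's algorithm to test which approximants are at least $2\mu$ on the window. For some multiple at least $k$ elements pass, and every element that passes has $P_i\ge\mu$ on the window. ∎

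### 2.2 The test functions

The *Kuhn triangulation of mesh* $1/M$ has top simplices $(v_0,\dots,v_{2D})$, where $v_0\in M^{-1}\mathbb Z^{2D}$ and the steps $M(v_j-v_{j-1})$ are the $2D$ unit vectors in some order. It is invariant under $\mathbb Z^{2D}$. Replacing $M$ by a multiple refines it.

Choose $M_1=2^{\mathrm{poly}(n)}$ so that moving $z\in[-1,2]^{2D}$ by at most $1/M_1$ in each coordinate changes each $P_i(z,t)$ by less than $\mu$. Let $\lambda_v(z)$ be the barycentric coordinate of $z$ at the vertex $v$, in the triangulation of mesh $1/M_1$. Call $v$ *active* at $z$ if $\lambda_v(z)>0$. At most $2D+1$ vertices are active at a point, and they can be found by sorting.

Write each vertex as $v=\bar v+(p,q)$ with $\bar v\in[0,1)^{2D}$ and $p,q\in\mathbb Z^D$. Define
$$S_v=S(\bar v),\qquad \tau_v(x,y)=t(\bar v)-p\cdot y\pmod 1 .$$
If $v$ is active at $z$, $i\in S_v$ and $|s|\le\frac1{8n}$, then (2) and Lemma 4 give
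$$P_i(z,\tau_v(z)+s)=P_i\big(z-(p,q),\,t(\bar v)+s\big)>0.$$
By (2), $P_i(z,\cdot)$ is negative on the opposite window. So for vertices $u,v$ active at $z$,
$$\big\|\tau_u(z)-\tau_v(z)-\tfrac12\big\|\le\tfrac1{4n}\quad\Longrightarrow\quad S_u\cap S_v=\emptyset. \tag{4}$$

For $j\in[m]$ and $0\le l<n$, define
$$F_{j,l}(z)=\sum_{v:\ c(S_v)=j}\lambda_v(z)\,e\big(-(2l+1)\tau_v(z)\big).$$
There are exactly $D$ of these functions. Translating both $v$ and $z$ by $(p,q)$ decreases $\tau_v(z)$ by $p\cdot y$ modulo 1, so $F_{j,l}$ has weight $2l+1$. On $[-1,2]^{2D}$ it is $2^{\mathrm{poly}(n)}$-Lipschitz, uniformly in $c$. It can be evaluated to polynomially many bits in polynomial time, using only the colors of the sets at active vertices.

The next lemma is a quantitative form of an argument of Adams, Bush and Frick [1] about the symmetric moment curve.

**Lemma 5.** Let $\gamma=(2n)^{-2n}/m$. If $|F_{j,l}(z)|<\gamma$ for all $j,l$, then the sets $S_v$ with $v$ active at $z$ include a monochromatic edge.

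*Proof.* Suppose they include none. Choose a color $j$ whose active vertices have total barycentric weight at least $1/m$. Let $T$ be the set of their phases $\tau_v(z)$. By (4), the sets $T$ and $T+\frac12$ are at distance more than $\frac1{4n}$.

The points of $T\cup(T+\frac12)$ cut the circle into arcs. Consider the arcs with one end in $T$ and the other in $T+\frac12$. They form $r$ antipodal pairs. The number $r$ is odd, because a half-turn starting in $T$ ends in $T+\frac12$. Each of these arcs is longer than $\frac1{4n}$, so $r\le2n-1$.

Let $u_1,\dots,u_r$ be the midpoints of these arcs, one from each pair, and put
$$G(t)=\pm\prod_{a=1}^r\sin 2\pi(t-u_a).$$
This function changes sign exactly at the $2r$ midpoints, so we can choose the sign to make it positive on $T$. Each factor has modulus at least $\frac1{2n}$ on $T$. Hence $G\ge(2n)^{-2n}$ on $T$.

Expanding the product writes $G$ as a combination of the functions $e(\pm(2l+1)t)$ with $0\le l<n$. The coefficients have total modulus at most 1. Therefore
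$$\gamma\le\sum_{v:\ c(S_v)=j}\lambda_v(z)\,G(\tau_v(z))\le\max_l|F_{j,l}(z)|,$$
a contradiction. ∎

### 2.3 A flow that finds a common near-zero

Rename the test functions $F_1,\dots,F_D$. Let $w_1,\dots,w_D$ be their weights, and put $W=\prod_r w_r>0$. We now use the Kuhn triangulation of mesh $1/M$, where $M=2^{\mathrm{poly}(n)}$ is a sufficiently large multiple of $M_1$, independent of $c$.

A *$j$-cochain* is a real function on the $j$-dimensional faces, whose vertices we always list in increasing order. We use the usual coboundary and cup product:
$$(\delta\alpha)(u_0,\dots,u_{j+1})=\sum_i(-1)^i\alpha(u_0,\dots,\widehat{u_i},\dots,u_{j+1}),$$
$$(\alpha\alpha')(u_0,\dots,u_{j+j'})=\alpha(u_0,\dots,u_j)\,\alpha'(u_j,\dots,u_{j+j'}).$$
They satisfy $\delta^2=0$ and $\delta(\alpha\alpha')=(\delta\alpha)\alpha'+(-1)^j\alpha\,\delta\alpha'$.

**A nonnegative cochain.** Put
$$\alpha(u,v)=x(u)\cdot\big(y(v)-y(u)\big),\qquad 
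\kappa(u,v,v')=\delta\alpha(u,v,v')=\big(x(v)-x(u)\big)\cdot\big(y(v')-y(v)\big).$$
The cochain $\kappa$ is $\mathbb Z^{2D}$-periodic, and $\delta\kappa=0$.

For a top simplex $\sigma$, let $\operatorname{sgn}\sigma$ be the sign of its order of steps relative to $x_1,y_1,\dots,x_D,y_D$. The value $\kappa^D(\sigma)$ is nonzero exactly when the steps come in consecutive pairs $(x_s,y_s)$. In that case $\operatorname{sgn}\sigma=1$. Thus
$$\operatorname{sgn}(\sigma)\,\kappa^D(\sigma)\in\{0,M^{-2D}\}. \tag{5}$$
Let $\sigma_0$ be the simplex that starts at 0 and has steps $x_1,y_1,\dots,x_D,y_D$. For $\sigma_0$ the value in (5) is positive.

**Phases.** For each grid point $\bar v\in[0,1)^{2D}$, compute a multiple $\theta_r(\bar v)$ of $1/M$ such that
$$\|\theta_r(\bar v)-\arg F_r(\bar v)/2\pi\|\le0.01\quad\text{whenever }|F_r(\bar v)|\ge\gamma/2.$$
Extend this to all grid points by $\theta_r(\bar v+(p,q))=\theta_r(\bar v)+w_r\,p\cdot y(\bar v)$ modulo 1. The same accuracy then holds everywhere, because $F_r$ has weight $w_r$.

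Let $b_r(u,v)\in[-\frac12,\frac12)$ be congruent modulo 1 to
$$\theta_r(v)-\theta_r(u)-w_r\,\alpha(u,v).$$
Translation by $(p,q)$ adds $w_r\,p\cdot(y(v)-y(u))$ to both $\theta_r(v)-\theta_r(u)$ and $w_r\alpha(u,v)$. So $b_r$ is periodic. Define
$$g_r=w_r\kappa+\delta b_r .$$
This cochain is periodic and satisfies $\delta g_r=0$. It is integer-valued, since $\delta b_r\equiv-w_r\kappa\pmod 1$. From now on we work on the triangulated torus $\mathbb R^{2D}/\mathbb Z^{2D}$.

Call a top simplex *successful* if its first vertex $v_0$ satisfies $|F_r(v_0)|<\gamma$ for all $r$. By Lemma 5, a successful simplex yields a monochromatic edge in polynomial time. We claim that
$$(g_1g_2\cdots g_D)(\sigma)=0\qquad\text{if $\sigma$ is not successful.} \tag{6}$$

To see this, represent $\sigma$ inside $[0,1]^{2D}$ and choose $r$ with $|F_r(v_0)|\ge\gamma$. For $M$ large enough, the Lipschitz bound ensures that on $\sigma$:

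- $|F_r|\ge\gamma/2$;
- $\arg F_r/2\pi$ varies by at most $0.01$;
- $|w_r\alpha|\le0.01$ and $|w_r\kappa|\le0.01$.

Hence $|b_r|\le0.04$ on the edges of $\sigma$, and $|g_r|\le0.13$ on its triangles. Since $g_r$ is integer-valued, it vanishes on all those triangles. This proves (6).

**The flow.** Define the $(2D-1)$-cochain
$$\omega=\sum_{r=1}^D(w_1\kappa)\cdots(w_{r-1}\kappa)\;b_r\;g_{r+1}\cdots g_D .$$
Its values are multiples of $M^{-2D}$ and are computable in polynomial time. The Leibniz rule gives a telescoping sum:
$$\delta\omega=g_1\cdots g_D-W\kappa^D. \tag{7}$$

Consider the graph whose nodes are the top simplices of the torus, with two nodes adjacent when they share a facet. Let $\sigma_j$ be the facet of $\sigma$ that omits $v_j$. Send
$$-M^{2D}\operatorname{sgn}(\sigma)\,(-1)^j\,\omega(\sigma_j)$$
units of flow out of $\sigma$ through $\sigma_j$. The two simplices containing a facet induce opposite orientations on it, so this is a consistent integer flow. By (7), the net outflow at $\sigma$ is
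$$M^{2D}\operatorname{sgn}(\sigma)\,\big(W\kappa^D-g_1\cdots g_D\big)(\sigma).$$

By (5) and (6), every node with negative net outflow is successful. Also, $\sigma_0$ has positive net outflow unless it is successful.

**Proof of Theorem 1.** If the net outflow at $\sigma_0$ is not positive, we already have a solution. Otherwise, split the flow into unit arcs, each named by its edge and a binary index. Every node has $2D+1$ neighbors. We can therefore number its incoming units, and separately its outgoing units, and convert between names and numbers in polynomial time.

At each node, let the successor of the $j$-th incoming unit be the $j$-th outgoing unit, if there is one. This defines a digraph on the unit arcs with in-degrees and out-degrees at most 1. Its successor and predecessor functions run in polynomial time. Strings that name no unit arc are isolated vertices.

The last outgoing unit at $\sigma_0$ has no predecessor, and we take it as the given source. Any unit with no successor enters a node of negative net outflow. That node is successful and yields a monochromatic edge. ∎

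**Proof of Corollary 3.** The net outflows sum to zero, and exactly $D!\,M^{2D}$ simplices have a nonzero value in (5). So for every coloring,
$$\sum_\sigma\operatorname{sgn}(\sigma)\,(g_1\cdots g_D)(\sigma)=W\cdot D!\,. \tag{8}$$
Each $\sigma$ lies in one simplex of mesh $1/M_1$. Its summand depends only on the colors of the at most $2D+1$ sets attached to that simplex, and these sets do not depend on $c$. By (6) and Lemma 5, the summand is zero unless they include a monochromatic edge.

Expand each summand as a linear combination of the monomials $\prod_S X_{S,j_S}$, with $S$ ranging over those sets. Every monomial that occurs is a multiple of some axiom $X_{S,j}X_{T,j}$. Let $Q$ be the sum of these expansions.

Now substitute $X_{S,m}=1-\sum_{j<m}X_{S,j}$ for every $S$. This changes $Q$ by a combination of the linear axioms, of degree at most $2D+1$. Each resulting monomial has at most one variable per set, and no variable $X_{S,m}$. Such monomials are linearly independent as functions of the coloring. By (8), the result is therefore the nonzero constant $W\cdot D!$. Dividing by it gives the refutation. ∎

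## 3. PPAD-hardness

Encode a set as a $\pm1$ vector. When $n-2k$ is small, disjoint $k$-sets are nearly antipodal, so a large Hadamard coefficient has opposite signs on them. Coloring each set by the index and sign of such a coefficient would use $2n$ colors. We replace the index by a short tag, and this replacement can fail only by finding a Brouwer fixed point.

### 3.1 The starting problem

Let $f:[0,1]^b\to[0,1]^b$ be $L$-Lipschitz in the maximum norm, with $L=79$. A *solution* is a point $x$ with $\|f(x)-x\|_\infty\le1/88$. Babichenko [3] proved that finding one takes $2^{\Omega(b)}$ randomized queries to $f$.

For PPAD-hardness we use PURE-CIRCUIT, which is PPAD-complete [5, Theorem 2.1]. An instance has $b$ nodes, each the output of exactly one gate. One must assign values in $\{0,1,\bot\}$ to the nodes, subject to two rules.

- A NOR gate outputs 1 if both inputs are 0, and outputs 0 if some input is 1.
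- A PURIFY gate has one input and two outputs. At least one output lies in $\{0,1\}$. If the input lies in $\{0,1\}$, both outputs equal it.

For the output of a NOR gate with inputs $u,v$, let the coordinate of $f$ be $\operatorname{clip}(\frac32-2\max(x_u,x_v))$. For the outputs of a PURIFY gate with input $u$, use $\operatorname{clip}(4x_u-1)$ and $\operatorname{clip}(4x_u-2)$. This map is 4-Lipschitz. Read coordinates at most $\frac14$ as 0, those at least $\frac34$ as 1, and the rest as $\bot$. Every solution for $f$ then satisfies all gates.

Running times below refer to this particular $f$. All other claims hold for every $L$-Lipschitz $f$.

A *tagged procedure* is a deterministic algorithm that either aborts with a solution for $f$, or returns an *output* and a *tag*. It is *$\delta$-stable* if any two inputs at distance at most $\delta$ that do not abort and receive the same tag also receive the same output.

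### 3.2 Avoiding a short list

Let $G=352$, so that $4/G=1/88$. Given $\ell\ge2$, let $R=O(\log\ell)$ be the least integer with $(1-2/G)^R\ell<1$. Put $p=bR$. A *seed* is an element of $U=\{0,\dots,G\}^p$.

**Lemma 6.** There is a polynomial-time tagged procedure with $p+1$ tags that does the following. Its input is a rational function $\mu:U\to[0,1]$, given as a list of at most $\ell$ nonzero values. Its output is a seed $a$ with $\mu(a)<1$. It is $(b\ell)^{-C_0}$-stable in the $\ell_1$ norm, for an absolute constant $C_0$.

*Proof.* Split $a/G$ into blocks $a^{(1)},\dots,a^{(R)}\in[0,1]^b$. Write $|\mu|=\sum_a\mu(a)$. Starting from $\mu_0=\mu$, compute for $r=1,\dots,R$:
$$x_r=\frac{\sum_a\mu_{r-1}(a)\,a^{(r)}}{\max(1,|\mu_{r-1}|)},\qquad u_r=f(x_r),$$
$$\mu_r(a)=\mu_{r-1}(a)\operatorname{clip}\big(2-G\|a^{(r)}-u_r\|_\infty\big).$$
Abort if some $x_r$ is a solution. Otherwise let $y=G\cdot(u_1,\dots,u_R)\in[0,G]^p$.

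We round $y$ after a shift, as in Saks and Zhou [18]. Choose the first $\alpha\in\{0,\frac1{p+1},\dots,\frac p{p+1}\}$ such that $\|y_s+\alpha\|\ge\frac1{2p+2}$ for all $s\in[p]$. Each coordinate excludes at most one value, so such an $\alpha$ exists. The tag is $\alpha$, and the output is the seed with $a_s=\lfloor y_s+\alpha\rfloor$.

*Correctness.* Suppose the output has $\mu(a)=1$. Since $\|a^{(r)}-u_r\|_\infty\le1/G$, we have $\mu_r(a)=1$ for all $r$, and hence $|\mu_r|\ge1$. By the choice of $R$, some $r$ satisfies $|\mu_r|>(1-2/G)|\mu_{r-1}|$.

For this $r$, more than a $1-2/G$ fraction of the mass of $\mu_{r-1}$ has its $r$-th block within $2/G$ of $u_r$. The mean of that block is $x_r$. Therefore $\|x_r-f(x_r)\|_\infty\le4/G$, and the procedure would have aborted.

*Stability.* Run the procedure on $\mu$ and $\mu'$, and put $\Delta_r=\|\mu_r-\mu'_r\|_1$. The numerator and the denominator of $x_r$ each change by at most $\Delta_{r-1}$, and $x_r'\in[0,1]^b$. Hence
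$$\|u_r-u_r'\|_\infty\le L\|x_r-x_r'\|_\infty\le\frac{2L\Delta_{r-1}}{\max(1,|\mu_{r-1}|)}.$$
It follows that
$$\Delta_r\le\Delta_{r-1}+G\,|\mu_{r-1}|\,\|u_r-u'_r\|_\infty\le(1+2LG)\Delta_{r-1}.$$
Thus $\|y-y'\|_\infty\le(1+2LG)^R\Delta_0=\ell^{O(1)}\Delta_0$. For a suitable $C_0$, this is less than $\frac1{2p+2}$ whenever $\Delta_0\le(b\ell)^{-C_0}$. Equal tags then give equal outputs.

*Running time.* Keep the values of $\mu_r$ over a common denominator. One round replaces a denominator $Q$ by one of size at most $2G\ell Q^2$. Since $2^R=\ell^{O(1)}$, all bit lengths stay polynomial. ∎

### 3.3 Selecting a nearly maximal coordinate

We use the list-decoding theorem of Guruswami and Sudan [8]. Given values at $s$ distinct points of $\mathbb F_q$, one can list all polynomials of degree at most $p$ that match more than $\sqrt{sp}$ of the values. This takes deterministic time polynomial in $s$, $p$ and $q$.

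**Lemma 7.** For each integer $K\ge1$ there is an integer $C$ with the following property. Let $B\ge b^2$ be a power of two that is sufficiently large in terms of $K$, and let $A=B^{2^K}$. There is a polynomial-time tagged procedure that, given $w\in\mathbb Q^A$, outputs an index $i$ with $w_i\ge\max w-1$. It has at most $B^{K+6}$ tags and is $A^{-C}$-stable in the maximum norm.

*Proof.* As in the isolation lemma [16], we perturb $w$ to reduce the number of near-ties for the maximum. Lemma 6 chooses the perturbations.

Take a prime $q$ with $A<q\le2A$, and use Lemma 6 with $\ell=A^2$. Then $p=O_K(b\log B)$. For large $B$ we have $2p<B$ and $q>G$.

Identify a seed $a$ with the polynomial $a(X)=\sum_{s=1}^p a_sX^s$ over $\mathbb F_q$. Its values at $1,\dots,A$, read as integers in $\{0,\dots,q-1\}$, form a vector $E(a)$. Define
$$\operatorname{Top}(v)=\{i:v_i\ge\max v-2q\},\qquad s_r=2p\,B^{2^{K-r}}\quad(0\le r\le K).$$
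Note that $s_{r+1}^2=2p\,s_r$ and $s_{r+1}<A$.

We construct vectors $v^0,\dots,v^K$ with $|\operatorname{Top}(v^r)|\le s_r$. Start with $v^0=2qw$, which qualifies because $s_0\ge A$.

*One round.* Given $v^r$, let $\operatorname{gap}(a)$ be the largest entry of $v^r+E(a)$ minus its $(s_{r+1}+1)$-st largest entry. Set
$$\mu(a)=\operatorname{clip}\big(2-8\operatorname{gap}(a)\big).$$
We show that $\mu$ has at most $\ell$ nonzero values and that they can be listed efficiently.

Suppose $\mu(a)>0$. Let $I$ index the $s_{r+1}+1$ largest entries of $v^r+E(a)$. These entries differ by less than $\frac14$, so $I\subseteq\operatorname{Top}(v^r)$. Fix $i_0\in I$. For every $i\in I$, the integer $E(a)_i-E(a)_{i_0}$ is the integer nearest to $v^r_{i_0}-v^r_i$. Thus the polynomial $a(X)-a(i_0)$ agrees with the word
$$i\longmapsto\operatorname{round}(v^r_{i_0}-v^r_i)\bmod q\qquad\big(i\in\operatorname{Top}(v^r)\big)$$
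in more than $s_{r+1}=\sqrt{2ps_r}$ places. Deleting the constant term of this polynomial recovers $a$. So we can find the support of $\mu$ by list decoding this word for every $i_0$ and testing the candidates.

To bound the size of the support, suppose that $N$ distinct polynomials each agree with one such word on a set of $s_{r+1}$ places. Any two of these sets share at most $p$ places. Cauchy–Schwarz gives
$$2pN^2=\frac{(Ns_{r+1})^2}{s_r}\le Ns_{r+1}+pN^2,$$
so $N\le A$. There are at most $A$ choices of $i_0$, and hence the support has size at most $A^2=\ell$.

Apply Lemma 6 to $\mu$, and abort if it aborts. It returns a tag $\alpha_r$ and a seed $a^r$ with $\operatorname{gap}(a^r)>\frac18$. Put
$$v^{r+1}=16q\,\big(v^r+E(a^r)\big).$$
Then $|\operatorname{Top}(v^{r+1})|\le s_{r+1}$, as required.

*Output and tag.* Output the first index $i$ that maximizes $v^K$. We have
$$\frac{v^K}{2q(16q)^K}=w+\sum_{r=0}^{K-1}\frac{E(a^r)}{2q(16q)^r},$$
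and the entries of the last sum lie in $[0,1]$. So $w_i\ge\max w-1$.

Since $|\operatorname{Top}(v^K)|\le 2pB\le B^2$, the product of $|i-i'|$ over $i'\in\operatorname{Top}(v^K)\setminus\{i\}$ is at most $A^{B^2}$. By Chebyshev's bound, the product of the primes up to $B^3$ is $2^{\Omega(B^3)}$, which is larger when $B$ is large. Let $\pi\le B^3$ be the least prime dividing none of these differences. The tag is
$$(\alpha_0,\dots,\alpha_{K-1},\ \pi,\ i\bmod\pi).$$
It takes at most $B^{K+6}$ values.

*Stability.* Suppose $w$ and $w'$ do not abort, receive the same tag, and satisfy $\|w-w'\|_\infty\le A^{-C}$. If the two runs choose the same seeds before round $r$, their vectors $v^r$ differ by at most $2q(16q)^rA^{-C}$.

Each value $\mu(a)$ is 16-Lipschitz in $v^r$. So the two inputs to Lemma 6 differ in $\ell_1$ norm by at most $32\ell\cdot2q(16q)^rA^{-C}$. If $C$ is large enough in terms of $K$, this is at most $(b\ell)^{-C_0}$, and the seeds of round $r$ agree too.

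By induction all seeds agree. For large enough $C$, the two final vectors then differ by at most $q$. The output $i'$ of the second run therefore lies in the set $\operatorname{Top}(v^K)$ of the first run. Since $i'\equiv i\pmod\pi$, we get $i'=i$. ∎

Lemma 7 uses few tags, but its stability radius is too small for our purpose. The next lemma increases the dimension while keeping the radius fixed.

**Lemma 8.** For each fixed $J$ there is a polynomial-time tagged procedure that, given $w\in\mathbb Q^{A^J}$, outputs an index $i$ with $w_i\ge\max w-J$. It has at most $B^{(K+6)J}$ tags and is $A^{-C}$-stable in the maximum norm.

*Proof.* Place the coordinates at the leaves of a complete $A$-ary tree of depth $J$. Give each node the maximum of the values below it. Descend from the root, at each step applying Lemma 7 to the values of the children. Output the leaf reached, and concatenate the $J$ tags.

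Each step loses at most 1. The values of the nodes are 1-Lipschitz in $w$. By induction on the depth, two inputs within $A^{-C}$ of each other that have equal tags follow the same path. ∎

### 3.4 Proof of Theorem 2

We may assume that $\varepsilon$ is rational. Choose the parameters in this order:

1. $K$ with $(K+6)/2^K<\varepsilon$;
2. $C$ as in Lemma 7;
3. $J$ with $C/J<\varepsilon$;
4. a power of two $B\ge b^2$, large in terms of these constants, with $B=O(b^2)$.

Put
$$n=A^J,\qquad \delta=A^{-C}=n^{-C/J},\qquad d=2\lceil n^{1/2-\varepsilon}\rceil,\qquad k=(n-d)/2 .$$
Then $n=b^{O(1)}$ is a power of two, and $n-2k=d$. For large $B$,
$$2B^{(K+6)J}\le n^\varepsilon\le d,\qquad \frac{\delta\sqrt n}{2d}\ge J+2. \tag{9}$$

Let $H_1,\dots,H_n\in\{\pm1\}^n$ be the rows of the Sylvester–Hadamard matrix. For a $k$-set $S$, let $x_S\in\{\pm1\}^n$ equal $+1$ exactly on $S$. Define
$$w_i(S)=\frac{\delta}{2d}\,\big|\langle H_i,x_S\rangle\big|.$$

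Run Lemma 8 on $w(S)$. If it returns an index $i$, color $S$ by the pair
$$\big(\text{tag},\ \operatorname{sign}\langle H_i,x_S\rangle\big).$$
If it aborts, give $S$ a fixed color from the same palette. The coloring is computable in polynomial time. By (9), it uses at most $n^\varepsilon\le n-2k+1$ colors.

By Parseval's identity, some $|\langle H_i,x_S\rangle|$ is at least $\sqrt n$. So $\max w(S)\ge J+2$ by (9). Any returned index $i$ therefore has $w_i(S)\ge2>\delta$, which means that
$$|\langle H_i,x_S\rangle|>2d. \tag{10}$$

Now let $S,T$ be disjoint sets of the same color, and suppose neither run aborts. The vector $x_S+x_T$ has $d$ entries equal to $-2$, and its other entries are zero. Hence
$$|\langle H_i,x_S\rangle+\langle H_i,x_T\rangle|\le2d\qquad\text{for all }i. \tag{11}$$
This gives $\|w(S)-w(T)\|_\infty\le\delta$. The tags are equal, so both runs return the same index $i$. By (10) and (11), the two inner products at $i$ have opposite signs. The colors therefore differ, a contradiction.

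So every monochromatic edge has an endpoint whose run aborts, and repeating that run produces a solution for $f$. This proves PPAD-hardness.

For a general $f$, computing one color takes at most $JKR=O(\log b)$ queries to $f$. Babichenko's bound thus gives a randomized lower bound of $2^{\Omega(b)}=2^{n^{\Omega(1)}}$ color queries. ∎

### 3.5 Other values of $n$ and $k$

With the full palette of $n-2k+1$ colors, hardness transfers to larger parameters in two ways.

- From $(n,k)$ to $(n+1,k)$: give one new color to all sets containing $n+1$.
- From $(n,k)$ to $(n+2,k+1)$: compose the coloring with Stahl's efficiently computable homomorphism of Kneser graphs [19], which is also Theorem 1 of [12].

So PPAD-hardness and the $2^{n^{\Omega(1)}}$ query bound hold for every efficiently computable $k=k(n)$ with $\min(k,n-2k)\ge n^{\Omega(1)}$.

Conversely, if $\min(k,n-2k)=n^{o(1)}$, then $2^{n^{o(1)}}$ randomized queries suffice. For small $k$, use Haviv's algorithm [10]. For small $n-2k$, search Schrijver's subgraph [7], which has at most $2n^{n-2k}$ vertices.
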